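\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\NSW}{\mathrm{NSW}}
\newcommand{\eps}{\varepsilon}

\title{A 7/5-Approximation of Nash Social Welfare\\ for Concave Utilities with Caps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Nash social welfare when indivisible goods come in several copies, further copies of a good have diminishing utility, and every agent has a cap on her total utility. The best approximation ratio known for this model is $e^{1/e}+\eps\approx1.445$, due to Chaudhury et al. We give a deterministic polynomial-time algorithm with ratio $7/5$. It returns the better of two allocations. One comes from an ascending auction. The other comes from a linear program and is repaired with the help of the first. We also show that the auction alone achieves the ratio $e^{1/e}+\eps$ when the agents have arbitrary weights.
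\end{abstract}

\section{Introduction}

There are $n$ agents and $m$ goods, and good $j$ consists of $k_j$ indivisible copies, called items. Agent $i$ derives utility $u_{i,j,\ell}$ from her $\ell$-th copy of good $j$, where $u_{i,j,1}\ge\dots\ge u_{i,j,k_j}\ge0$, and she has a cap $c_i$. These numbers are integers and are listed explicitly. If her bundle $x_i$ contains $m(j,x_i)$ copies of good $j$, her capped utility is
\[ \bar u_i(x_i)=\min\Big(c_i,\ \sum_j\sum_{\ell\le m(j,x_i)}u_{i,j,\ell}\Big). \]
We want an allocation $x$ with large \emph{Nash social welfare} $\NSW(x)=(\prod_i\bar u_i(x_i))^{1/n}$. We show how to find one within a factor $7/5$ of the optimum in deterministic polynomial time.

Most earlier work concerns additive utilities, that is, single copies and no caps. Cole and Gkatzelis~\cite{CG} obtained the first constant ratio by rounding a spending-restricted market equilibrium, and Cole et al.~\cite{Cole} lowered the ratio to $2$. Anari et al.~\cite{AGSS} reached $e$ with stable polynomials. Barman, Krishnamurthy and Vaish~\cite{BKV} reached $e^{1/e}+\eps$ with allocations that are price-envy-free up to one item.

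Caps were treated by Garg, Hoefer and Mehlhorn~\cite{GHM} and multiple copies by Anari et al.~\cite{AMGV}. Chaudhury, Cheung, Garg, Garg, Hoefer and Mehlhorn~\cite{CCGGHM} combined the two models and proved the ratio $e^{1/e}+\eps$. This is the theorem that we improve. They also proved that the upper bounds on the optimum used in~\cite{CG} and~\cite{BKV} coincide. This common bound has gap $e^{1/e}$~\cite{Cole}, so a better ratio cannot be proved against it.

A more recent approach uses the configuration LP. Feng and Li~\cite{FL} rounded it to get $e^{1/e}+\eps$ for additive utilities and weighted agents, and Feng, Hu and Li~\cite{FHL} gave a compact relaxation with the same guarantee. Viswanathan~\cite{V} then obtained a randomized $(e^{1/e}-c)$-approximation for unweighted additive utilities, for some small constant $c>0$. Building on Kalaitzis et al.~\cite{KMNPS}, that algorithm assigns the large items by dependent rounding and passes small items to the agents who receive no large item. The result does not cover caps or multiple copies. For general submodular utilities, with or without weights, the ratio $3.56+\eps$ is known~\cite{BFHLZ}.

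We share with~\cite{V} the idea of matching large items and reserving small items for the unmatched agents. The difficulty is that these agents compete for the small items, and one agent left empty-handed makes the objective zero. Caps add a second difficulty: an item may satiate one agent and be small for another. We first run an auction, which produces prices and an allocation $A$. We then solve a linear program in which an agent either is matched to one item or claims a set of items, and we round it without protecting anybody from losing her claims. An agent who ends up with too little takes items of her bundle in $A$ back. This can set off a long chain of further withdrawals, but the prices give a potential that never decreases along the chain. The result is an allocation $B$. The bids in the auction depend on the caps, and they are chosen so that a fixed average of $\ln\NSW(A)$ and $\ln\NSW(B)$ can be compared with the optimum agent by agent.

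Several ingredients are standard. The auction combines ascending prices, as in~\cite{GK}, with the up-to-one-item invariant of~\cite{BKV,CCGGHM}. The rounding uses pipage steps~\cite{AS} and the $1-1/e$ estimate for independently chosen configurations~\cite{FGMS}. Falling back on a first solution resembles the rematching step of~\cite{GHV}.

We do not determine the best possible ratio. The known lower bounds are $\sqrt{8/7}\approx1.069$ unless $\mathrm P=\mathrm{NP}$~\cite{GHM}, and about $1.076$ by a reduction from unique games~\cite{Vhard}. We also do not claim the envy and Pareto guarantees of~\cite{CCGGHM} for our allocation.

Section~\ref{main} describes the algorithm, bounds its ratio (Section~\ref{factor}) and bounds its running time (Section~\ref{time}). Section~\ref{weights} treats weighted agents.

\section{Algorithm and Analysis}\label{main}

Let $M=\sum_jk_j$. We may assume that the caps are finite and that $u_{i,j,\ell}\le c_i$. Let $U=\max_ic_i$. We also assume that the optimum is positive, which can be tested by bipartite matching. Throughout, $\delta\in(0,1)$ is a small rational constant. We compute with exact reals until Section~\ref{time}.

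A triple $(i,j,\ell)$ is a \emph{slot} of agent $i$, and it can hold one copy of good $j$. Every agent has a \emph{scale} $s_i>0$. The \emph{value} of her slot $(i,j,\ell)$ is $v=s_iu_{i,j,\ell}$, and her scaled cap is $C=s_ic_i\ge v$. When the agent is clear, we omit her index and write $\bar t=\min(t,C)$. If her items are placed in distinct slots of total value $t$, her scaled capped utility is at least $\bar t$.

\subsection{Quotas and Bids}

We use the constants
\[ \rho=0.437,\qquad \rho'=0.455,\qquad \lambda=0.62,\qquad p_0=0.472,\qquad p_1=0.62. \]
An agent with scaled cap $C$ has the \emph{bid limit}
\[ \xi=\begin{cases}\max(0.256+0.2C,\ 0.162+0.27C)&\text{if }C\le2,\\ \max(0.702,\ \ln C)&\text{if }C\ge2,\end{cases} \]
and the \emph{quota} $f=Ce^{-\xi}$. Let $\hat b(v)=\rho'v$ if $\rho'v<p_1$, and $\hat b(v)=\ln(v+\frac12)$ otherwise. Her \emph{bid} for a slot of value $v\le C$ is
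\[ b(v,C)=\begin{cases}\min(\hat b(v),\xi)&\text{if this minimum is at least }p_0,\\ \rho v&\text{otherwise.}\end{cases} \]

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] $\xi$ and $f$ are non-decreasing in $C$. We have $f\le\min(1,C)$, and $f=1$ for $C\ge2.02$. Moreover, $\xi<p_0$ if and only if $C<1.08$. If $\xi$ is at least $p_0$, $0.49$, or $p_1$, then $f$ is at least $0.67$, $0.7$, or $0.9$, respectively.
\item[(b)] $\xi\ge0.65f$.
\item[(c)] $b$ is non-decreasing in both arguments, and $b<p_0$ exactly in the second case of its definition. Also $\max(\ln v,\ 0.3\ln(1+v))\le b(v,C)\le\min(\xi,\ \ln(1+v))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $C\le2$ the slope of $\xi$ is at most $0.27<1/C$, and for $C\ge2$ we have $f=\min(Ce^{-0.702},1)$. The numerical bounds follow by evaluating at $C=1.08$, $1.17$ and $1.69$.

(b) We may assume $\xi<0.65$, and we must show $\xi e^\xi\ge0.65C$. The tangent at $0.525$ gives $\xi e^\xi\ge2.577\xi-0.466$. The definition of $\xi$ gives $0.65C\le3.25\xi-0.832$ and $0.65C\le2.408\xi-0.39$. The first bound suffices for $\xi\le0.5$ and the second for $\xi\ge0.5$.

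(c) The function $\hat b$ is increasing because $\ln(p_1/\rho'+\frac12)>0.621$. In the second case of the definition, either $\xi<p_0$, and then $\rho v\le\rho C\le\xi$ because $C<1.08$, or $\rho v\le\hat b(v)<p_0\le\xi$. So in this case $b<p_0$ and $b\le\xi$, and monotonicity follows. The remaining lower bounds hold for each of $\rho v$, $\hat b(v)$ and $\xi$, and $\rho v\le\hat b(v)\le\ln(1+v)$.
\end{proof}

\subsection{The Auction}

The \emph{price} $p_g$ of an item $g$ is the current bid of the slot that holds it. An unassigned item has price $\delta/M$. Initially all items are unassigned and $s_i=\delta/(MU)$ for all $i$. As long as the filled slots of some agent $i$ have total value below her quota, we perform the following step.

\begin{quote}
If, for some good $j$, the bid of the first empty slot of $i$ for $j$ exceeds the price of a cheapest copy of $j$, move that copy into this slot. Otherwise, multiply $s_i$ by $1+\delta$.
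\end{quote}

The moved copy does not belong to $i$, since her own copies cost at least her bid. If it has an owner, we take it from that owner's last filled slot for $j$. Thus the filled slots of an agent for a good always form a prefix. Prices never decrease. The initial bids are at most $\delta/M$, so every agent raises her scale at least once. We call $s_i/(1+\delta)$ her \emph{previous scale}.

\begin{lemma}\label{inv}
The following holds for every agent at all times.
\begin{enumerate}
\item[(a)] The total value of her filled slots is at most $f+\max(f,v)$, where $v$ is the largest of these values.
\item[(b)] At her previous scale, the bid of each empty slot is at most the price of every copy of its good, and the bid of each filled slot is at most the price of the item in it.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Before she acts, her total is below $f$. Afterwards it is below $f+v$ if she took an item, and below $2f$ if she raised her scale. The loss of an item preserves the bound.

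(b) The claim for filled slots follows from the monotonicity of $b$. The claim for empty slots holds initially and whenever she raises her scale. When a slot is emptied, its current bid is the lowest price of its good. Since prices never decrease, the claim persists.
\end{proof}

From now on, scales and prices are the final ones, and $A$ is the final, possibly partial, allocation. For an allocation $x$ let
\[ L(x)=\sum_i\ln\big(s_i\bar u_i(x_i)\big). \]
This differs from $n\ln\NSW(x)$ by a term that does not depend on $x$.

\subsection{The Second Allocation}

We divide the items into three classes. Each item has a \emph{size} $w_g$, a \emph{recall value} $\Lambda_g$ and a coefficient $\kappa_g$:
\[
\begin{array}{l|c|c|c|c}
\text{class}&\text{price}&w_g&\Lambda_g&\kappa_g\\ \hline
\text{cheap}&p_g<p_0&p_g/\rho&\lambda w_g&1/e\\
\text{middle}&p_0\le p_g<p_1&p_g/\rho'&4p_g-1.24&0.465\\
\text{expensive}&p_g\ge p_1&0&p_g+\lambda&0
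\end{array}
\]
In each class $\lambda w_g\le\Lambda_g$. For a fixed agent define
\[ \gamma(t)=\ln\bar t-\lambda t,\qquad \chi=\gamma(f),\qquad \phi(V)=\lambda V+\min\big(\chi,\ \gamma(\max(V,f))\big). \]
The function $\gamma$ is concave and increases on $(0,f]$. Lemma~\ref{basic} gives $\min(\xi,\ln2)\ge\lambda f$, which says
\begin{equation}\label{twof} \gamma(2f)\ge\chi. \end{equation}
By concavity, $\phi(V)-\lambda V$ is non-increasing. We also have $\phi(V)=\min(\chi+\lambda V,\ \ln\overline{\max(V,f)})$, so $\phi$ is non-decreasing in both $V$ and $C$.

Agent $i$ places a set $S$ of items as follows. Items of $A_i$ go into the slots they have in $A$. The other copies of each good go, in a fixed order, into the successive slots that are empty in $A$. Let $v_g(S)$ be the value of the slot that receives $g$. She has two kinds of \emph{plans}.
\begin{itemize}
\item She can \emph{claim} a set $S$, possibly empty. The \emph{worth} of this plan is $\phi(\sum_{g\in S}\min(v_g(S),w_g))$, and its \emph{fee} is $\sum_{g\in S}\kappa_g\lambda w_g$.
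\item She can \emph{anchor} at an item $g$ that is not cheap and has $v=v_g(\{g\})>0$. The worth is $\min(\ln v,\chi+\Lambda_g)$, and the fee is $0.143\lambda w_g$.
\end{itemize}
Let $N_i(P)$ be the worth of plan $P$ minus its fee. We solve the linear program
\begin{equation}\label{LP}
\max\sum_{i,P}N_i(P)\,y_{i,P}\quad\text{s.t.}\quad \sum_Py_{i,P}=1\ \ \forall i,\qquad \sum_i\sum_{P\text{ uses }g}y_{i,P}\le1\ \ \forall g,\qquad y\ge0.
\end{equation}

Suppose that every agent has chosen a plan and that the anchors are distinct. We give each item to the agent anchored at it, if there is one, and otherwise to one of its claimants, if there are any. All other claims on the item \emph{fail}.

\begin{lemma}\label{round}
From a feasible solution of \eqref{LP} with value $Y$ we can compute plans with distinct anchors such that their total worth, minus $\lambda w_g$ for every failed claim on an item $g$, is at least $Y$.
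\end{lemma}

\begin{proof}
Let $z_{ig}$ be the weight with which $i$ anchors at $g$. Then $z$ is a fractional matching. Put $q_i=1-\sum_gz_{ig}$ and $\beta_g=\sum_iz_{ig}$. Let $\mu_i$ be the distribution of the plan of $i$ conditioned on its being a claim, or the empty claim if $q_i=0$. Let $\mu_{ig}$ be the probability that this claim contains $g$. We keep the $\mu_i$ fixed and vary $z$. Let $W(z)$ be the expected total worth, which is affine in $z$, and let
\[ \Phi(z)=W(z)-\sum_g\lambda w_g\Big[\sum_iq_i\mu_{ig}-(1-\beta_g)\Big(1-\prod_i(1-q_i\mu_{ig})\Big)\Big]. \]
Suppose that $z$ is integral and that the unmatched agents draw their claims independently from the $\mu_i$. Then the bracket is the expected number of failed claims on $g$. By the method of conditional expectations, it therefore suffices to find an integral $z$ with $\Phi(z)\ge Y$.

Consider the initial $z$ and an item $g$, and let $D=\sum_iq_i\mu_{ig}\le1-\beta_g$. The bracket is at most $D-(1-\beta_g)(1-e^{-D})$. For $\beta_g=0$, and in particular for cheap items, this is at most $D/e$ by convexity. For $\beta_g=1-D$ it equals $De^{-D}$, and the tangent at $0.48$ gives $De^{-D}\le0.143(1-D)+0.465D$. The bound is affine in $\beta_g$, so it is always at most $0.143\beta_g+0.465D$. Hence the fees cover the subtracted terms, and $\Phi(z)\ge Y$.

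While $z$ is fractional, take a cycle or a maximal path of fractional edges, and alternately add and subtract a common amount along it. The vector $z$ remains a fractional matching as long as its entries stay in $[0,1]$. For a cycle, none of the variables $q_i,\beta_g$ changes. For a path, exactly two of them change, and they change by opposite amounts. The nonlinear part of $\Phi$ is multilinear in these variables and has non-positive mixed second derivatives. So $\Phi$ is convex along the move, and one of the two extreme moves makes a further edge integral without decreasing $\Phi$.
\end{proof}

We now repair the allocation given by these plans. Every agent gets a \emph{reserve} contained in $A_i$, a threshold $h\le f$, and a \emph{defect} $d\ge0$. The defect is used only in the analysis. If $A_i$ contains an item of value $v>f$, we call it her \emph{top item} and write $p$ and $\Lambda$ for its price and recall value. Her other items then have total value $r\le f$ by Lemma~\ref{inv}. There are three types of agents.
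\begin{enumerate}
\item She has no top item. The reserve is $A_i$, $h=f$, and $d=0$.
\item She has a top item and $r\ge0.58f$. The reserve is $A_i$ without the top item, $h=r$, and $d=\chi-\gamma(r)$.
\item She has a top item and $r<0.58f$. The reserve is the top item. Let $\sigma$ be $0$, $4(p-p_0)$, or $\lambda$ according as this item is cheap, middle, or expensive. Then $h=fe^{-\sigma}$ and $d=\max(d_1,d_2,d_3)$, where
\[ d_1=\chi-\gamma(h),\qquad d_2=\chi+\Lambda-\ln v,\qquad d_3=\chi+\Lambda+\lambda h-\ln\overline{v+h}. \]
\end{enumerate}
An item of $A_i$ with value $v'\le f$ is cheap, so its price is $\rho v'$ and its recall value is $\lambda v'$.

Each item carries a \emph{credit} for its holder. An item obtained by claiming $S$ has credit $\lambda\min(v_g(S),w_g)$. An anchor has credit $\min(\ln v_g(\{g\})-\chi,\Lambda_g)$. We repeat the following step as long as it applies, and we call the resulting allocation $B$.

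\begin{quote}
Choose an agent who holds no anchor, whose total credit is below $\lambda h$, and who has not yet recalled all of her reserve. She \emph{recalls} a further reserve item $g$: it is taken from its holder, if any, is put into the slot it has in $A$, and gets credit $\Lambda_g$.
\end{quote}

The reserves are disjoint, so a recalled item never moves again and there are at most $M$ steps. The algorithm returns the better of $A$ and $B$, with unassigned items distributed arbitrarily.

\begin{lemma}\label{repair}
$L(B)$ is at least $Y$ minus the sum of the defects.
\end{lemma}

\begin{proof}
For each agent let $R$ be the worth of her plan minus the credit she would have if she received all its items. For a claim of worth $\phi(V)$ we have $R=\min(\chi,\gamma(\max(V,f)))$. For an anchor we have $R=\chi$, and we put $V=0$. By Lemma~\ref{round}, the sum of all $R$ and all credits is at least $Y$ before the repair. No credit of an item $g$ exceeds $\Lambda_g$, so a recall does not decrease the total credit. It remains to show that the logarithm of an agent's final scaled utility is at least $R-d$ plus her final credit.

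This is clear if she still holds her anchor. Suppose that she is of type~3 and has recalled her top item. Her other items have credit $\lambda t$ with $0\le t<h$, and they have value at least $t$. By concavity in $t$, we have $\ln\overline{v+t}-\Lambda-\lambda t\ge\chi-\max(d_2,d_3)\ge R-d$.

In all other cases her credit is $\lambda t$ for some $t$ that is at most the value of her items. We have $t\ge h$, because for types~1 and~2 the whole reserve has credit at least $\lambda h$. We also have $t\le\max(V,2f)$, because a recall happens only below $h\le f$ and adds at most $f$. Concavity and \eqref{twof} give $\gamma(t)\ge\min(\gamma(h),\gamma(\max(V,2f)))\ge R-d$.
\end{proof}

\subsection{Analysis of the Approximation Factor}\label{factor}

For a fixed agent let $a=\rho f-\ln f$. This quantity is non-increasing in $C$. We prove one inequality for her bundle in $A$ and one for her bundle in an optimal allocation. When we add them over all agents, $a$ and the prices cancel. We write $p(S)=\sum_{g\in S}p_g$, and we note that $0.3\lambda=0.186$ and $\rho+0.3\lambda=0.623$.

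\begin{lemma}\label{Aside}
If $A_i$ has total value $t$, then $p(A_i)-\ln\bar t+0.3d\le a$.
\end{lemma}

\begin{proof}
For type~1 we have $f\le t\le2f$ and $p(A_i)=\rho t$. By \eqref{twof} and concavity, $\ln\bar t\ge\ln f+\lambda(t-f)$. The claim follows since $\lambda\ge\rho$.

For the other types put $y=v/f>1$. We must show $E(r)+0.3d\le0$, where
\[ E(r)=p-\rho(f-r)-\min\big(\xi,\ \ln(y+r/f)\big) \]
is convex in $r$. We first observe that
\begin{equation}\label{star} p\le\min\big(\xi,\ \ln(y+0.58)\big). \end{equation}
The bound $p\le\xi$ is in Lemma~\ref{basic}. If the top item is cheap, then $y\le1.61$: either $C<1.08$ and $y\le e^{p_0}$, or $v<p_0/\rho'$ and $f\ge0.67$. On $[1,1.61]$ we have $\rho y\le\ln(y+0.58)$, and $p=\rho v\le\rho y$. If the top item is middle, then $y\ge v\ge p/\rho'$, and $p\le\ln(p/\rho'+0.58)$ on $[p_0,p_1]$. By concavity, both inequalities need only be checked at the endpoints. If the top item is expensive, then $v\ge p_1/\rho'$ and $p\le\ln(v+\frac12)$. This proves \eqref{star}.

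\medskip\noindent\emph{Type 2.} The function $E(r)+0.3(\chi-\gamma(r))$ is convex, and it is non-positive at $r=f$ by \eqref{star}. At $r=0.58f$ it is at most
\[ \big[p+0.1635-0.2616f\big]-\min\big(\xi,\ \ln(y+0.58)\big). \]
If $f\ge0.625$, the bracket is at most $p$ and \eqref{star} applies. If $f<0.625$, then $C<1.08$, the top item is cheap, and $f\ge0.62C$. So the bracket is at most $0.164+0.275C\le\xi$. The bracket also equals $f(\rho y-0.2616)+0.1635$, which is at most $0.625\rho y\le\ln(y+0.58)$.

\medskip\noindent\emph{Type 3.} Here $d$ does not depend on $r$, and \eqref{star} gives $E(0.58f)\le-0.183f$. By convexity it suffices to prove
\begin{equation}\label{two} d\le0.61f\qquad\text{and}\qquad p-\rho f-\ln y+0.3d\le0. \end{equation}
With $\theta=e^{-\sigma}$ we have
\[ d_1=\sigma-\lambda f(1-\theta),\quad d_2=\Lambda-\lambda f-\ln y,\quad d_3=\Lambda-\lambda f(1-\theta)-\min\big(\xi,\ln(y+\theta)\big). \]

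If the top item is cheap, then $\theta=1$ and $\Lambda=\lambda v$, so $d\le\lambda f(y-1)\le0.61f$. The left side of the second inequality in \eqref{two} is at most $0.623(y-1)-\ln y$, which is non-positive on $[1,1.61]$.

Assume from now on that the top item is not cheap. Then $\xi\ge p\ge p_0$ and $f\ge0.67$. For a middle item we have $\Lambda=\sigma+0.648$ and
\begin{equation}\label{mid} y+\theta\ \ge\ \frac{p_0}{\rho'}+\frac{\sigma}{1.82}+e^{-\sigma}\ \ge\ \frac{p_0}{\rho'}+\frac{1+\ln1.82}{1.82}\ >\ 1.915\ >\ e^{0.648}. \end{equation}
For an expensive item we have $\theta>\frac12$. In both classes, therefore, $\min(\xi,\ln(y+\theta))\ge p$. Since also $\sigma\le\Lambda-p$, we get
\[ \max(d_1,d_3)\le\Lambda-p-\lambda f(1-\theta). \]
For middle items the right side increases with $p$, and at $p=p_1$ it is at most $0.62-0.277f$. The same bound holds for expensive items. It is at most $0.61f$ if $f\ge0.7$. If $f<0.7$, then $p\le\xi<0.49$ and $\Lambda-p<0.23<0.61f$. Moreover,
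\[ d_2\le\Lambda-\lambda-\ln v\le p-\ln v\quad\text{for expensive items},\qquad d_2\le4p-1.86-\ln(p/\rho')\quad\text{for middle items}. \]
The first bound is at most $\ln(1+\rho'/(2p_1))<0.313$. The second increases with $p$ and is below $0.311$ at $p_1$. This proves $d\le0.61f$.

For the second inequality in \eqref{two}, let
\[ d^*=\max\big(\sigma-\lambda(1-\theta),\ \Lambda-\lambda-\ln v\big). \]
We have $d_2\le d^*$ and $d_1\le d^*+0.29(1-f)$. For an expensive item $d_3\le d_1$. For a middle item, \eqref{mid} and Lemma~\ref{basic}(b) give $d_3\le d_1+0.648(1-f)$. Hence $d\le d^*+(1-f)$. Since $\ln f-\rho f\le-\rho-0.563(1-f)$, it suffices to show
\[ p-\ln v+0.3d^*\le\rho. \]
For an expensive item $d^*\le0.334$, and the left side is below $0.313+0.101$. For a middle item we may replace $v$ by its lower bound $p/\rho'$. The left side then becomes a convex function of $p$, which is below $0.4354$ at $p_0$ and below $0.406$ at $p_1$.
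\end{proof}

The next lemma concerns an arbitrary scaled cap $C$ and arbitrary values $v_g$. Worths, $f$ and $a$ are computed from these.

\begin{lemma}\label{Oside}
Let $O$ be a set of items with values $v_g\le C$, total value $V>0$, and prices $p_g\ge b(v_g,C)$. Then the claim of $O$ or an anchor at an item of $O$ has worth minus fee $N$ with
\begin{equation}\label{goal} 1.3\ln\bar V-0.3N-p(O)+a\le\rho. \end{equation}
\end{lemma}

\begin{proof}
Call an item \emph{ordinary} if it is cheap, or middle with $p_g\ge\rho'v_g$, or expensive with $p_g\ge0.5545v_g$. Call it \emph{special} otherwise. An ordinary item has $p_g\ge\rho v_g$; for cheap items this follows from Lemma~\ref{basic}(c). A special item has $v_g>1$. It also has $p_g\ge\min(\hat b(v_g),\xi)$, because this minimum is either the bid or less than $p_0$.

\medskip\noindent\emph{Case 1: all items are ordinary.} We claim $O$. Every item satisfies
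\[ p_g-0.186\,\kappa_gw_g-0.186\big(v_g-\min(v_g,w_g)\big)\ge0.3685\,v_g. \]
For expensive items this is the definition. For the others it follows from $w_g\ge v_g$, since $\rho-0.186/e$ and $\rho'-0.186\cdot0.465$ both exceed $0.3685$. As $\phi(V)-\lambda V$ is non-increasing, we obtain $0.3N+p(O)\ge0.3\phi(V)+0.3685V$. Since $\phi(V)\ge\min(\chi+\lambda V,\ln\bar V)$, it suffices to bound both
\[ G_1=1.3\ln(\bar V/f)-0.5545V+0.623f\qquad\text{and}\qquad G_2=\ln(\bar V/f)-0.3685V+\rho f \]
by $\rho$. If $f=1$, then $G_1\le1.3(\ln(1.3/0.5545)-1)+0.623<0.431$, and $G_2\le\rho$ because $\ln V\le V/e$.

If $f<1$, then $C<2.02$ and $\xi\le0.702$, and both expressions are largest at $V=C$. There $G_1-G_2=0.3(\xi-\lambda f(e^\xi-1))\ge0$. So we need only bound
\[ G(C)=1.3\xi-0.5545C+0.623\,Ce^{-\xi}. \]
This function decreases for $C\ge2$, where $\xi=0.702$. Substituting either of the two linear pieces of $\xi$ gives a function that is concave on $[0,2]$. Evaluate the first at $C=1.16$ and the second at $C=1.55$. In both cases the value is below $0.4356$ and the derivative lies in $(-0.0008,0)$. Hence $G<0.4356+1.55\cdot0.0008<\rho$.

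\medskip\noindent\emph{Case 2: some special item $g$ has $p_g\ge\xi$.} We anchor at $g$ and write $v,p,\Lambda$ for its data. By Lemma~\ref{basic}(c) and $v>1$,
\[ p(O\setminus\{g\})\ge0.3\sum_{g'\ne g}\ln(1+v_{g'}/v)\ge0.3\ln(V/v). \]
Also $\ln v-\chi\le\xi+\lambda f$. So the left side of \eqref{goal} is at most
\[ \xi-p+\rho f+0.186\cdot0.143\,w_g+0.3\max(0,\ \xi+\lambda f-\Lambda). \]
If $g$ is expensive, the last two terms vanish and we are done. If $g$ is middle, we use $\xi\le p$ and $\Lambda=4p-1.24$, and it suffices to show
\begin{equation}\label{anchor} \rho f+0.059p\le\rho\qquad\text{and}\qquad0.623f\le0.065+0.841p. \end{equation}
Let $F(x)=(x-0.162)e^{-x}/0.27$, which is increasing and concave on $[0,1]$. From $\xi\ge0.162+0.27C$ we get $f\le F(\xi)\le F(p)$. Thus $f\le F(p_1)<0.913$, and the tangent at $0.55$ gives $f\le0.11+1.31p$. For $p\in[p_0,p_1]$ these two bounds imply the two inequalities in \eqref{anchor}.

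\medskip\noindent\emph{Case 3: there are special items, and all of them cost less than $\xi$.} Then every special item has $p_g\ge\hat b(v_g)$. A middle item with this property is ordinary, so the special items are expensive. Hence $\xi>p_1$ and $f\ge0.9$. We anchor at the most valuable special item, with data $v,p,\Lambda$. Its fee is zero. Its worth is $\ln v$, because $\chi+\Lambda=p+\ln f+\lambda(1-f)\ge\ln v$. Indeed, this is clear for $f=1$, and for $f<1$ we have $v<2.02$ and $p-\ln v>0.2$.

Any other special item with $v_{g'}>2.5$ costs more than $\ln3>1.3\ln2$, and removing it from $O$ reduces $\bar V$ by a factor of at most two. Removing it therefore does not decrease the left side of \eqref{goal}, and we may assume that there is no such item. Since $\hat b(x)\ge\rho x$ on $[0,2.5]$, all items other than the anchor now have $p_{g'}\ge\rho v_{g'}$. It remains to show
\[ \big[1.3\ln\bar V-\rho V+a-\rho\big]+\rho v-0.3\ln v\le p. \]
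If $v\ge3$, then $a=\rho$, the bracket decreases for $V\ge v$, and the left side is at most $\ln v\le p$.

Let $v<3$. If $f=1$, the bracket is at most $1.3(\ln(1.3/\rho)-1)<0.11725$. If $f<1$, then $\bar V<2.02$ and $f\ge0.9$, and the bracket is at most $0.032+0.062$. So it suffices to show that $T(v)=0.11725+\rho v-0.3\ln v$ is at most $p$. The function $T$ is convex and increasing on $[1,3]$. We have $T(p_1/\rho')<0.61991$ and $T(3)<1.1$. Hence $T(v)<p_1\le p$ for $v\le p_1/\rho'$. On $[p_1/\rho',3]$, comparison at the endpoints gives $T(v)\le\ln(v+\frac12)\le p$.
\end{proof}

\begin{theorem}\label{ratio}
Let $x^*$ maximize Nash social welfare, and let $B$ be computed from a solution of \eqref{LP} whose value is within $n\delta$ of the optimum. Then
\[ \ln\frac{\NSW(x^*)}{\max(\NSW(A),\NSW(B))}\le\frac{0.437+3.3\,\delta}{1.3}. \]
\end{theorem}

\begin{proof}
Copies of a good are interchangeable. So we may assume that $x_i^*$ contains the items in the first $\min(m(j,x_i^*),m(j,A_i))$ slots that $i$ fills for good $j$ in $A$. The placement of $x^*_i$ then uses a prefix of the slots for every good, and the values $v_g(x_i^*)$ add up to her scaled uncapped utility.

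By Lemma~\ref{inv}(b), we can apply Lemma~\ref{Oside} to $x_i^*$ at the previous scale of $i$. Let $P_i$ be the resulting plan. Passing to the final scale does not decrease its worth, does not change its fee, and does not increase $a$. For an anchor we also use $v_g(\{g\})\ge v_g(x_i^*)$. The logarithm of her scaled utility grows by at most $\delta$. Together with Lemma~\ref{Aside}, and with $d^{(i)}$ denoting her defect, we get
\[ 1.3\ln\big(s_i\bar u_i(x_i^*)\big)\le\ln\big(s_i\bar u_i(A_i)\big)+0.3\big(N_i(P_i)-d^{(i)}\big)+p(x_i^*)-p(A_i)+\rho+1.3\delta. \]
We sum over $i$. The prices cancel except for the items unassigned in $A$, which cost at most $\delta$ in total. The plans $P_i$ form a feasible solution of \eqref{LP}, so Lemma~\ref{repair} gives $\sum_i(N_i(P_i)-d^{(i)})\le L(B)+n\delta$. Therefore
\[ 1.3\,L(x^*)\le L(A)+0.3\,L(B)+n(\rho+3.3\delta). \qedhere \]
\end{proof}

\subsection{Polynomial Running Time}\label{time}

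\begin{lemma}\label{steps}
The number of steps of the auction is polynomial in $n$, $M$, $\log U$ and $1/\delta$.
\end{lemma}

\begin{proof}
Let $\Delta=\ln U+3$ and $\zeta_k=\ln s_k$. We show that an agent $i$ below her quota has $\zeta_i<n\Delta$. Otherwise there is a $Z\in\{\Delta,2\Delta,\dots,n\Delta\}$ such that no $\zeta_k$ lies in $(Z-\Delta,Z)$. Let $H=\{k:\zeta_k\ge Z\}$, so that $i\in H$. Filled slots have positive utility, so those of agents in $H$ have value above $2$. By Lemma~\ref{inv}(a), every agent in $H$ holds at most one item, and $i$ holds none.

Since the optimum is positive, we can match the agents to distinct items such that every agent has positive utility for her first copy of the matched good. Let $n_j$ agents of $H$ be matched to copies of good $j$. If each of them currently holds a copy of $j$, then $H$ holds at least $n_j$ copies. If one of them holds none, then all copies of $j$ cost at least $Z-\delta$, by Lemmas~\ref{inv}(b) and~\ref{basic}(c). Agents outside $H$ bid at most $1+\ln U+Z-\Delta=Z-2$, and unassigned items cost less than $1$. So $H$ holds all $k_j\ge n_j$ copies. Summing over $j$, we find that $H$ holds at least $|H|$ items, a contradiction.

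Thus every agent passes through polynomially many scales, and there are polynomially many possible bids. Every other step strictly raises the price of an item to one of these bids.
\end{proof}

\begin{lemma}\label{solve}
A feasible solution of \eqref{LP} with polynomial support and value within $n\delta$ of the optimum can be found in polynomial time.
\end{lemma}

\begin{proof}
Round each number $\min(v_g(S),w_g)<1.37$ down to a multiple of $\delta/M$. This lowers the worth of a claim by at most $\lambda\delta$, and it leaves $O(M^2/\delta)$ possible arguments of $\phi$. To separate over the dual program we must find, for a given agent and given item costs, a plan that maximizes worth minus fee minus cost. Anchors can be enumerated. For claims we process the items good by good, in the order used for placement. We record the rounded total and the number of copies of the current good taken from outside $A_i$. This number determines the slot of the next such copy. Dynamic programming then gives the least fee plus cost for each total. The ellipsoid method yields an optimal solution of the rounded program with polynomial support.
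\end{proof}

The rounding takes at most $nM$ pipage steps and one pass of conditional expectations, and the repair takes at most $M$ steps.

It remains to discuss precision. Cheap and middle bids are rational, and the class of a bid is decided by rational comparisons. We tabulate the expensive bids in advance and round them up, monotonically and by at most $\delta$, to rational numbers. We compute worths with additive error at most $\delta$, and quotas and thresholds with relative error at most $\delta$. No bid changes its class. Within a class, the estimates above are Lipschitz in the price and in the logarithms of the quota and threshold. So the bound of Theorem~\ref{ratio} grows by $O(\delta)$. Since
\[ 0.437/1.3<0.33616<0.33647<\ln(7/5), \]
a sufficiently small absolute constant $\delta$ gives the main result.

\begin{theorem}
For separable concave utilities with multiple copies and caps, there is a deterministic polynomial-time algorithm that computes an allocation $x$ with $\NSW(x^*)\le\frac75\NSW(x)$.
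\end{theorem}

\section{Agents with Weights}\label{weights}

Let the agents have weights $\omega_i>0$ with sum one, and consider the objective $\prod_i\bar u_i(x_i)^{\omega_i}$. With weights, the configuration LP has integrality gap $e^{1/e}$ already for additive utilities~\cite{BFHLZ}. We show that the auction alone attains this ratio in our model, which extends both~\cite{CCGGHM} and~\cite{FL}. Kell and Sun~\cite{KS} used a related primal-dual method for a smoothed version of the weighted objective. The function $\psi$ below is the one underlying the relaxations of~\cite{CG,FHL}.

\begin{theorem}
For separable concave utilities with multiple copies and caps, weighted Nash social welfare can be approximated within $e^{1/e}+\eps$ in time polynomial in the input size and $1/\eps$.
\end{theorem}

\begin{proof}
Raise every weight to at least $\delta/(n\lceil1+\log_2U\rceil)$. This changes the sum of the weights by at most $\delta$. It also changes the logarithm of the objective by at most $\delta$ for every allocation with positive utilities. Let $\psi(v)=v$ for $v\le1$ and $\psi(v)=1+\ln v$ for $v\ge1$. Run the auction with quota $f=\min(1/e,C)$ and bids $\omega_i\psi(v)$. Lemma~\ref{inv} is unchanged. The proof of Lemma~\ref{steps} applies with $\zeta_k=\omega_k\ln s_k$, and the lower bound on the weights keeps the number of scales polynomial.

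Fix an agent. Let $\hat C=\min(C,1)$ and $K=\hat C-\ln\hat C\ge1$; note that $K$ is non-increasing in $C$. Any values $v_g\le C$ with sum $V$ satisfy
\begin{equation}\label{w1} \ln\bar V+K\le\sum_g\psi(v_g). \end{equation}
For $C\le1$ this says $\ln\bar V-V\le\ln C-C$. For $C>1$ it follows from $1+\ln V\le\psi(V)$ and the subadditivity of $\psi$. Her bundle in $A$, of total value $t$, satisfies
\begin{equation}\label{w2} \sum_{g\in A_i}\psi(v_g)-\ln\bar t\le K+1/e. \end{equation}
Indeed, if it contains a value $v\ge1$, then the other values add up to at most $1/e$, and $\psi(v)-\ln\bar t\le1$. Otherwise the left side is the convex function $t-\ln\bar t$ with $f\le t\le\hat C+1/e$, and the bound holds at both endpoints.

Label an optimal allocation as in the proof of Theorem~\ref{ratio}, and apply \eqref{w1} to it at the previous scales. Add \eqref{w2}, multiply by $\omega_i$, and sum over the agents. By Lemma~\ref{inv}(b), the bids for the optimal bundles add up to at most the total price, which exceeds the sum of the bids for $A$ by at most $\delta$. So the logarithm of the ratio is at most $1/e+O(\delta)$. We take $\delta$ to be a small multiple of $\eps$.
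\end{proof}

\end{document}
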